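# Counting dihedral subgroups beyond Selberg's exponent 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** Erlandsson and Souto found the asymptotic number of conjugacy classes of infinite dihedral subgroups of length at most $L$ in a lattice of $\mathrm{PSL}_2\mathbb R$. Selberg's lattice point theorem upgrades this to an expansion with error $O(e^{2L/3})$. We prove the error $O(e^{(2/3-\eta)L})$, for all $L$, for every lattice outside a set of positive Hausdorff codimension in any Teichmüller space of real dimension at least four. Cusps are allowed. The same power saving holds in the hyperbolic circle problem at prescribed points, including on the diagonal.

## 1. Introduction

### Previous results

Let $\Gamma<G=\mathrm{PSL}_2\mathbb R$ be a lattice with 2-torsion. An infinite dihedral subgroup of $\Gamma$ preserves a geodesic of $\mathbb H$. Its *length* is the length of the quotient of that geodesic. Let $\mathcal D_\Gamma(L)$ be the number of conjugacy classes of such subgroups of length at most $L$. The classes of maximal ones correspond to the primitive reciprocal geodesics of trace at most $2\cosh L$.

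Let $\sigma$ run over representatives of the conjugacy classes of involutions. Write $p_\sigma$ for the fixed point of $\sigma$ and $n_\sigma$ for the order of its stabilizer. Extending Sarnak's result for the modular group [Sa], Erlandsson and Souto [ES] proved
$$\mathcal D_\Gamma(L)\sim \frac1{4|\chi^{or}(\Gamma\backslash\mathbb H)|}\Big(\sum_\sigma \frac1{n_\sigma}\Big)^2e^L. \tag{1.1}$$
Parkkonen and Paulin [PP] extended this to pinched negative curvature. For arithmetic lattices they obtained an error $O(e^{(1-\kappa)L})$ with some $\kappa>0$.

A stronger benchmark comes from the hyperbolic circle problem. Let $\rho$ be the hyperbolic distance and $N(L;z,w)=\#\{\gamma\in\Gamma:\rho(z,\gamma w)\le L\}$. Let $\phi_j$ be a real orthonormal basis of the Laplace eigenfunctions with eigenvalues $s_j(1-s_j)$, $\frac12<s_j\le1$. Put $c(s)=\sqrt\pi\,\mathbf\Gamma(s-\frac12)/\mathbf\Gamma(s+1)$, where $\mathbf\Gamma$ is Euler's function. Selberg's theorem [Iw, Theorem 12.1] states that
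$$N(L;z,w)=\mathcal M(L;z,w)+O(e^{2L/3}),\qquad \mathcal M(L;z,w)=\sum_jc(s_j)\phi_j(z)\phi_j(w)e^{s_jL}. \tag{1.2}$$
By the elementary identity in §2, this gives for every $\Gamma$
$$\mathcal D_\Gamma(L)=\mathcal A_\Gamma(L)+O(e^{2L/3}),\qquad \mathcal A_\Gamma(L)=\frac12\sum_jc(s_j)\Big(\sum_\sigma\frac{\phi_j(p_\sigma)}{n_\sigma}\Big)^2e^{s_jL}. \tag{1.3}$$
The term $s_j=1$ is (1.1). I regard (1.3) as known, and it is the bound to be beaten.

The known improvements of (1.2) do not improve (1.3), which involves prescribed points and includes the diagonal $z=w$.

- Chatzakos, Cherubini, Lester and Risager [CCLR] save a factor $L^{1/6}$ for the modular group, at Heegner points of different discriminants.
- Biró [Bi] obtains the exponent $9/14+\varepsilon$ for the modular group, in local mean square over $z=w$.
- Chatzakos and Dimakis [CD] obtain the exponent $1/2+\varepsilon$ for cocompact groups, fixed $w$ and almost every $z$. They note that their method does not reach prescribed pairs or the diagonal. They also suggest averaging over Teichmüller space, which they report having tried without success.

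### New results

Suppose $\Gamma\backslash\mathbb H$ has genus $g$ and a total of $n$ cone points and cusps. Its Teichmüller space $\mathcal T$ has real dimension $d=6g-6+2n$. Write $\Gamma_m$ for the lattice at $m\in\mathcal T$, and put
$$\beta=\frac{d-3}{2d+6}.$$

**Theorem 1.** *Let $\Gamma$ be a lattice with 2-torsion and $d\ge4$. There is a set $\mathcal E\subset\mathcal T$ of Hausdorff dimension at most $d-\beta$ such that, for every $m\notin\mathcal E$, there is $\eta>0$ with*
$$\mathcal D_{\Gamma_m}(L)=\mathcal A_{\Gamma_m}(L)+O_m\big(e^{(2/3-\eta)L}\big)\qquad\text{for all }L\ge1 .$$
*The same formula counts the primitive reciprocal geodesics of length at most $2L$. On each compact subset of $\mathcal T$, a single $\eta$ works for almost every $m$.*

By a *chart* we mean a closed coordinate cube $U\subset\mathcal T$ together with a smooth family of diffeomorphisms $F_m$ of $\mathbb H$, for $m$ near $U$, such that $\Gamma_m=F_m\Gamma F_m^{-1}$. We require $F_m$ to agree with an isometry on each horoball of a fixed $\Gamma$-invariant system of disjoint cusp horoballs. Charts are obtained by taking smooth local families of hyperbolic metrics and identifying their standard cusp neighbourhoods. The interiors of countably many charts cover $\mathcal T$.

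**Theorem 2.** *Let $\Gamma$ be any lattice with $d\ge4$. Fix a chart and any $z,w\in\mathbb H$, possibly equal. For every $m\in U$ outside a set of Hausdorff dimension at most $d-\beta$, there is $\eta>0$ with*
$$N_{\Gamma_m}(L;F_mz,F_mw)=\mathcal M_{\Gamma_m}(L;F_mz,F_mw)+O_m\big(e^{(2/3-\eta)L}\big)\qquad\text{for all }L\ge 1.$$
*A single $\eta$ works for almost every $m\in U$.*

To my knowledge these are the first pointwise power savings over $2/3$ for dihedral subgroups, or on the diagonal, for any lattice. The condition $d\ge4$ excludes exactly $(g,n)=(0,3),(0,4),(1,1)$. In particular the modular group is not covered. The saving $\eta$ is not explicit.

### Method

Averaging in $m$ reduces the problem to showing that few pairs of geodesic segments have nearly equal lengths and nearly equal length gradients. This may fail for some segments, such as those confined to a subsurface. We therefore define *typical* segments (§4) and bound the others separately. For typical segments we prove Fourier decay of the joint distribution of length and gradient (§§5–6).

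The induction on scales in §5 is modelled on Dyatlov and Jin's version of Dolgopyat's method [DJ]. Cutting group elements into blocks to prove Fourier decay appears in [BD]. Section 4 uses the Hopf argument and a Margulis function, the latter as in [At].

## 2. Theorem 2 implies Theorem 1

Let $Z(L)$ be the number of $\Gamma$-orbits of ordered pairs of distinct involutions whose fixed points are at distance at most $L$. The action on such pairs is free, so
$$Z(L)=\sum_{\sigma,\sigma'}\frac{N(L;p_\sigma,p_{\sigma'})}{n_\sigma n_{\sigma'}}+O(1).$$

A maximal dihedral subgroup is the stabilizer of its axis. Label the fixed points of its involutions consecutively by $\mathbb Z$. It acts on the labels by $j\mapsto\pm j+2l$, $l\in\mathbb Z$. For each $k\ge1$ there are two orbits of ordered pairs of labels differing by $k$. Dihedral subgroups of index $k$ correspond to residues mod $k$. They form one conjugacy class if $k$ is odd and two if $k$ is even. Hence $Z(L)=2\sum_{k\ge1}\mathcal D^{\max}_\Gamma(L/k)$, and
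$$\mathcal D_\Gamma(L)=\tfrac12Z(L)+\tfrac12Z(L/2),\qquad \mathcal D^{\max}_\Gamma(L)=\tfrac12Z(L)+O(Le^{L/2}).$$

With (1.2) this gives (1.3). Since $F_m$ carries fixed points of involutions to fixed points of involutions, Theorem 1 follows by applying Theorem 2 to the finitely many pairs $(p_\sigma,p_{\sigma'})$ in each chart. ∎

## 3. The variation of distance

From now on $L$ is large and $X=e^L$. Fix a chart and $m_0\in U$. Rename $\Gamma_{m_0}$, $F_{m_0}z$, $F_{m_0}w$ and $F_mF_{m_0}^{-1}$ as $\Gamma$, $z$, $w$ and $F_m$. **All constants in §§3–6 are uniform in $m_0\in U$.**

Identify $G$ with $T^1\mathbb H$ so that the identity is the downward vector at $i$. The geodesic flow is then $h\mapsto ha_t$, where $a_t(v)=e^{-t}v$.

Let $Y=\nabla_mF_m|_{m_0}$, a $d$-tuple of vector fields. The field $\gamma_*Y-Y$ is Killing for each $\gamma\in\Gamma$, and $Y$ is Killing on each cusp horoball. Compactness of the complement of the cusps gives:

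**(Y)** On every ball of radius 2, $Y$ differs from a Killing field by a field of bounded hyperbolic $C^3$ norm.

Define the symmetric, $\Gamma$-invariant functions
$$S(p,q)=\nabla_m\rho(F_mp,F_mq)|_{m_0}\in\mathbb R^d,\qquad D(p,q)=(\rho(p,q),S(p,q))\in\mathbb R^{1+d}.$$
By the first variation formula, $S(p,q)$ is the integral along $[p,q]$ of $f(h)=\langle\nabla_hY,h\rangle$. The function $f$ lies in $C_c^\infty(\Gamma\backslash G;\mathbb R^d)$. It has mean zero because the area is independent of $m$. Since $f$ is bounded and Lipschitz, exponential convergence of geodesics gives
$$|S(p,q)-S(p',q')|\ll1+\rho(p,p')+\rho(q,q'). \tag{3.1}$$

Write $\ell_\gamma(m)=\rho(F_mz,F_m\gamma w)$, $\ell_\gamma=\ell_\gamma(m_0)$ and $S_\gamma=S(z,\gamma w)$.

**Lemma 3.** *Wherever $\ell_\gamma(m)\ge1$, we have $|\nabla^k\ell_\gamma(m)|\ll\ell_\gamma(m)^k$ for $k=1,2$.*

*Proof.* By uniformity it suffices to treat $m_0$. Choose $O(\ell_\gamma)$ equally spaced tangent vectors $h_j$ along $[z,\gamma w]$, including both ends, with spacing $t\le1$. Let $h_j(m)$ be the normalized image of $h_j$ under $dF_m$. The matrices $h_{j-1}(m)^{-1}h_j(m)$ have bounded derivatives in $m$, by equivariance and compactness. At $m_0$ they have operator norm $e^{t/2}$. The squared Hilbert–Schmidt norm of their product is $2\cosh\ell_\gamma(m)$. By the Leibniz rule its $k$-th derivatives at $m_0$ are $O(\ell_\gamma^ke^{\ell_\gamma})$, and the claim follows. ∎

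For a function of two variables, put $\square\Phi=\Phi(p,q)-\Phi(p',q)-\Phi(p,q')+\Phi(p',q')$. Given a frame $h\in G$, put
$$o=h(i),\qquad p_u=h(-1/u),\qquad q_v=h(v).$$

**Lemma 4.** *Let $u=x+it$, $u'=x'+it'$, $v=y+is$, $v'=y'+is'$ have moduli at most $1/L$ and imaginary parts at least $e^{-2L}$. Form $\square$ with the points $p_u,p_{u'},q_v,q_{v'}$.*

*(a) We have $|\square D|\ll L|u-u'||v-v'|$.*

*(b) If $t,t'\le|x-x'|=e^{-n}$ and $s,s'\le|y-y'|=e^{-n'}$, then*
$$\square\rho=2(x-x')(y-y')\big(1+O(L^{-2})\big),$$
$$\square S=-2(x-x')(y-y')\big(S(p_{x+ie^{-n}},o)+S(o,q_{y+ie^{-n'}})+O(1)\big).$$

*Proof.* Assume $h=1$. Subtracting a Killing field from $Y$ does not change $S$, so we may assume $Y$ is bounded in $C^3$ on the ball of radius 2 about $i$. Regard the components of $Y$ as complex-valued functions. Killing fields are then real quadratic polynomials.

By (Y), the Euclidean derivatives satisfy $|\nabla^3Y|\ll s^{-2}$. Integrating downwards on the region $|y|\le1$, $0<s\le1$ gives
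$$|\nabla^2Y|\ll1/s,\qquad|\nabla Y|\ll\log(2/s),\qquad|Y|\ll1 .$$
A real quadratic $Q$ satisfies $\partial_s\Re Q=s\,\partial_s^2\Re Q$ and $\partial_y\Re Q=\Im Q/s$. By (Y), both identities hold for $Y$ up to $O(1)$. Also $S(y+i,y+is)=\Im Y(y+i)-\Im Y(y+is)/s$. With (3.1) this yields
$$\partial_s\Re Y=O(1),\qquad\partial_y\Re Y=-S(i,y+is)+O(1).$$

Let a dot denote $\nabla_m$ at $m_0$, so that $\dot y=\Re Y(v)$. In general $|\dot y-\dot y'|\ll L|v-v'|$. In case (b), integrate from $v'$ up to height $e^{-n'}$, then horizontally, then down to $v$. This gives
$$\dot y-\dot y'=-(y-y')\big(S(i,y+ie^{-n'})+O(1)\big). \tag{3.2}$$
The same estimates hold for $u$, since $u\mapsto-1/u$ is an isometry fixing $i$.

The distance formula gives $2\cosh\rho(p_u,q_v)=(1+2xy+|u|^2|v|^2)/(ts)$. Consequently
$$\rho(p_u,q_v)=-\log t-\log s+2xy+E(u,v), \tag{3.3}$$
where $E$ is real analytic near $0$ and each of its monomials has degree at least two in $(x,t)$ and at least two in $(y,s)$. Thus $\nabla_u\nabla_vE=O(L^{-2})$. The bounds $|Y|\ll1$ and $|\nabla Y|\ll L$ give $\nabla_u\nabla_v\dot E=O(1)$. Therefore
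$$\square\rho=2(x-x')(y-y')+O(L^{-2}|u-u'||v-v'|),$$
$$\square S=2(\dot x-\dot x')(y-y')+2(x-x')(\dot y-\dot y')+O(|u-u'||v-v'|).$$
Both parts follow, using (3.2) for (b). ∎

## 4. Typical geodesics

Put $S_h(t)=\int_0^tf(ha_s)\,ds$. Fix a small $\varepsilon>0$ and $B\ge1$. Call $h\in G$ *typical* if, for every $W\in[\varepsilon L/2,L/3]$ and every affine hyperplane $\Pi\subset\mathbb R^d$,
$$\big|\{t\in[0,L/3-W]:\operatorname{dist}(S_h(t+W)-S_h(t),\Pi)\le B\}\big|\le\varepsilon L .$$

**Proposition 5.** *There is $c=c(\varepsilon,B)>0$ such that, for large $L$, the atypical unit vectors at $z$ are covered by $X^{1/3-c}$ arcs of length $X^{-1/3}$. The same holds at $w$.*

*Proof.* Let $\mathrm{vol}$ be the Haar probability measure on $\Gamma\backslash G$.

**Step 1: anti-concentration.** We claim that for each $B'$,
$$\sup_\Pi\mathrm{vol}\{h:\operatorname{dist}(S_h(t),\Pi)\le B'\}\to0\qquad(t\to\infty). \tag{4.1}$$

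Suppose not. Then along a sequence of times there are unit vectors $\xi_t\to\xi$ and reals $c_t$ such that the laws of $(h,\xi_t\cdot S_h(t)-c_t)$ converge vaguely to a nonzero finite measure on $\Gamma\backslash G\times\mathbb R$. Its first marginal is at most $\mathrm{vol}$.

Let $\mathsf n_s$ be the contracting horocycle subgroup, and put
$$\Delta(h,s)=\lim_{t\to\infty}\xi\cdot(S_{h\mathsf n_s}(t)-S_h(t)).$$
The convergence is uniform in $h$ and locally uniform in $s$. Hence the limit measure is invariant under $(h,x)\mapsto(h\mathsf n_s,x+\Delta(h,s))$. By ergodicity of the horocycle flow, its first marginal is a positive multiple of $\mathrm{vol}$.

Let $\Psi(h)$ be the smallest median of its conditional measure over $h$. For each $s$ we have $\Psi(h\mathsf n_s)-\Psi(h)=\Delta(h,s)$ almost everywhere. It follows that $\Psi(h)-\Psi(ha_1)-\xi\cdot S_h(1)$ is horocycle invariant, hence constant. The constant is zero by the ergodic theorem, since $f$ has mean zero. So for integers $t$,
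$$\xi\cdot S_h(t)=\Psi(h)-\Psi(ha_t)\quad\text{almost everywhere}. \tag{4.2}$$

Let $\mathsf n'_s$ be the expanding horocycle subgroup. Translation is continuous in measure, so $\Psi(h\mathsf n_s'a_t)-\Psi(ha_t)\to0$ in measure as $t\to-\infty$. By (4.2), $\Psi(h\mathsf n'_s)-\Psi(h)$ also agrees almost everywhere with a continuous function of $(h,s)$. The products $\mathsf n_{s_1}\mathsf n'_{s_2}\mathsf n_{s_3}$ with $s_2\neq0$ parametrize an open subset of $G$. By Fubini's theorem, $\Psi$ therefore has a continuous version, and then (4.2) holds everywhere.

In particular $\xi\cdot f$ integrates to zero over every closed geodesic. Thus every geodesic length function has zero derivative in the direction $\xi$. This contradicts the classical fact that the differentials of these functions span the cotangent space of $\mathcal T$, and (4.1) follows.

For fixed $t$, the law of $S_h(t)$ varies continuously with $m_0$. Given $B'$ and $\varepsilon_1>0$, apply (4.1) with $B'+1$ and use compactness of $U$. We obtain a finite set of multiples of $\log2$ such that, for each $m_0$, one of them, say $t_*$, makes the supremum in (4.1) at most $\varepsilon_1$.

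For the rest of the proof, give the circle of directions at $z$ its uniform probability. Put $t_j=j\log2$, and call the $2^j$ equal dyadic arcs the arcs of *level* $j$. Rays in one such arc stay at bounded distance up to time $t_j$.

**Step 2: cusps.** We claim there is a compact $\mathcal C\subset\Gamma\backslash G$ such that, outside a set of directions of exponentially small probability, the ray spends at most $\varepsilon L/2$ of the time interval $[0,L]$ outside $\mathcal C$.

Let the *depth* of a point be its distance to the complement of the cusp horoballs. Fix a large integer $q$. Let $\alpha_j$ be the maximum of $e^{\mathrm{depth}/2}$ at time $t_{jq}$ over the level $jq$ arc containing the given direction.

If $\alpha_j$ is large in terms of $q$, that arc stays in one horoball for a further time $t_q$. Place the centre of this horoball at $\infty$. A ray leaving $z$ at angle $\phi$ from the upward vertical has height $\asymp(\Im z)e^t/(1+\phi^2e^{2t})$ at time $t$. Integrating over the arc gives $\mathbb E(\alpha_{j+1}\mid\text{level }jq)\ll q2^{-q/2}\alpha_j$. So, for suitable $q$ and $C$, in all cases
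$$\mathbb E(\alpha_{j+1}\mid\text{level }jq)\le\alpha_j/4+C .$$

For $0<\varepsilon_2<1$ put $\alpha_j'=\alpha_j+C/\varepsilon_2$. The conditional mean of $\alpha'_{j+1}$ is always at most $(1+\varepsilon_2)\alpha_j'$. It is at most $\alpha'_j/2$ when $\alpha_j\ge8C/\varepsilon_2$. If $Z_J$ counts the indices $j<J$ of the latter kind, iteration gives $\mathbb E\,2^{Z_J}\ll(1+\varepsilon_2)^J$. For small $\varepsilon_2$, Markov's inequality proves the claim.

**Step 3: large deviations.** Let $I$ be an arc of level $j$ such that $Ia_{t_j}$ comes within bounded distance of $\mathcal C$. Consider its thickening
$$\{ha_{t_j+t}\mathsf n_s:h\in I,\ |t|,|s|\le1\}.$$
This set has bounded diameter. By the Iwasawa formula for Haar measure, its normalized parameter measure projects to a measure at most $C_0\,\mathrm{vol}$, with $C_0$ depending only on $\mathcal C$. By (3.1), thickening changes integrals of $f$ along forward rays by $O(1)$.

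Take $B'$ in Step 1 sufficiently large in terms of $B$. Then, for any hyperplane, the proportion of $h\in I$ for which $S_h(t_j+t_*)-S_h(t_j)$ lies within $B+O(1)$ of that hyperplane is at most $C_0\varepsilon_1$.

Fix $W>t_*$ and $\Pi$. For $j\le L$ with $t_j+t_*\ge W$, let $E_j$ be the union of the arcs of level $j+j_*$, where $j_*=t_*/\log2$, that contain a vector $h$ with both of the following properties:

- $ha_{t_j}$ is within flow time 1 of $\mathcal C$;
- $S_h(t_j+t_*)-S_h(t_j+t_*-W)$ is within $B+C'$ of $\Pi$.

Here $C'$ is a sufficiently large constant independent of $t_*$. By (3.1), $S_h(t_j)-S_h(t_j+t_*-W)$ varies by $O(1)$ on an arc of level $j$. Hence $\mathbb P(E_j\mid\text{level }j)\le C_0\varepsilon_1$.

Split the indices into residue classes mod $j_*$. The probability that at least $\varepsilon L/4$ of the $E_j$ occur is at most
$$j_*\,2^{L/j_*+1}(C_0\varepsilon_1)^{\varepsilon L/(4j_*)} .$$
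This is exponentially small once $\varepsilon_1$ is small enough.

All the integrals involved have size $O(L)$. So, up to errors $O(1)$, only $L^{O(1)}$ pairs $(W,\Pi)$ need be considered. A vector within $X^{-1/3}$ of an atypical one is either exceptional in Step 2, or lies in at least $\varepsilon L/4$ of the $E_j$ for one of these pairs. The $X^{-1/3}$-neighbourhood of the atypical set thus has exponentially small measure, which proves the proposition. ∎

## 5. An oscillatory matrix with a rough phase

**Lemma 6.** *For every $\varepsilon>0$ there is $\Lambda\ge1$ with the following property. Let $\kappa>0$, $H\ge\Lambda$, $N_1\ge0$, and suppose $W=\log(\Lambda\kappa)$ lies in $[0,N_2]$. Let $A,A'\subset[-\frac12,\frac12)$ be $e^{-N_1}$-separated and $e^{-N_2}$-separated respectively. Let $\omega:[0,\infty)^2\to[-H\kappa,H\kappa]$ be $\kappa$-Lipschitz in each variable. Suppose $\Phi:A\times A'\to\mathbb R$ satisfies*
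$$|\square\Phi-(x-x')(y-y')\,\omega(n,n')|\le\kappa|x-x'||y-y'| \tag{5.1}$$
*whenever $|x-x'|=e^{-n}$ and $|y-y'|=e^{-n'}$. Then the $\ell^2$ operator norm satisfies*
$$\|(e^{i\Phi(x,y)})\|^2\ll_\varepsilon H^3\exp(N_1+N_2+\varepsilon W-\mathfrak g),$$
*where*
$$\mathfrak g=\big|\{n\in[0,\min(N_1,W)]:|\omega(n,W-n)|>2\Lambda\kappa\}\big| .$$

*Proof.* Let $R$ be a large power of 2 and $\Lambda=R^2$. Implied constants are absolute until the last line.

**Scales.** Put $\Omega=\max(|\omega|,\Lambda\kappa)$. Then $\log\Omega$ is $\Lambda^{-1}$-Lipschitz in each variable. Let $n_j=j\log R$ for $0\le j\le J=\lfloor\min(N_1,W)/\log R\rfloor$. There is a unique $n_j'\ge0$ with
$$n_j+n_j'=\log\Omega(n_j,n_j').$$
Let $r_j\in(\frac12e^{-n_j'},e^{-n_j'}]$ be a power of 2. Then $r_{j+1}\asymp Rr_j$ and $R^{-j}r_j\asymp1/\Omega(n_j,n_j')$.

Call $j<J$ *good* if $|\omega(n_j,n_j')|>\Lambda\kappa$. If $j$ is not good, then $n_j'=W-n_j$, and $|\omega(n,W-n)|\le2\Lambda\kappa$ on $[n_j,n_{j+1}]$. Hence
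$$\#\{\text{good }j\}\cdot\log R\ge\mathfrak g-\log R. \tag{5.2}$$

**The inductive quantity.** Fix $a\in\ell^2(A)$. Partition $[-\frac12,\frac12)$ into intervals $I$ of length $R^{-j}$, and also into intervals $V$ of length $r_j$. Discard those missing $A$ and $A'$ respectively. Choose $x_I\in A\cap I$ and put
$$G_I(y)=\sum_{x\in A\cap I}a(x)e^{i(\Phi(x,y)-\Phi(x_I,y))}.$$
Let $\|G\|_V=\sup|G|+|V|^{3/4}[G]_{3/4}$, where the supremum and the Hölder seminorm are taken on $A'\cap V$. Define
$$E_j=\sum_{I,V}|V|\,\|G_I\|_V^2 .$$

At level $J$, (5.1) gives $\|G_I\|_V\ll H\sum_{x\in I}|a(x)|$. At level $0$ there is one interval $I$, and $r_0^{-1}\ll He^{N_2}$. Using the separation of $A$ and $A'$, we get
$$E_J\ll H^2R^{-J}e^{N_1}\|a\|^2,\qquad\sum_{y}\Big|\sum_xa(x)e^{i\Phi(x,y)}\Big|^2\ll He^{N_2}E_0. \tag{5.3}$$
We will show that
$$E_j\ll E_{j+1}\ \text{ if $j$ is good},\qquad E_j\ll RE_{j+1}\ \text{ always}. \tag{5.4}$$

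**One step.** Fix $I$ at level $j$, with children $I_l$, and fix $V$ at level $j+1$. Put $g_l=\|G_{I_l}\|_V$ and $g^2=\sum_lg_l^2$. We have
$$G_I=\sum_le^{i\phi_l}G_{I_l},\qquad\phi_l=\Phi(x_{I_l},\cdot)-\Phi(x_I,\cdot).$$
Rescale $V$ to $[0,1)$, and put $k_l=(x_{I_l}-x_I)\,r_{j+1}\,\omega(n_j,n_j')$. Then $|k_l|\ll R$. If $j$ is good, each unit interval contains $O(1)$ of the $k_l$.

Write $|x_{I_l}-x_I|=bR^{-j}$, and let $b'=|y-y'|$ in the rescaled variable. By (5.1) and the Lipschitz bound on $\omega$,
$$|\phi_l(y)-\phi_l(y')-k_l(y-y')|\ll\frac R\Lambda\, bb'\log\frac{R}{bb'}\ll (b')^{3/4}.$$
Therefore $G_I=\sum_le^{ik_ly}\tilde G_l(y)$, where $\tilde G_l$ has $C^{3/4}$ norm $O(g_l)$. Extend $\tilde G_l$ to a function on $\mathbb R$ supported in $[-1,2]$ with the same bound. Its Sobolev norm of order $2/3$ is then also $O(g_l)$.

Split $\tilde G_l=G_l'+G_l''$ into low and high frequencies by a smooth Fourier cutoff at $R$. Each child $V'$ of $V$ has rescaled length $\asymp1/R$, and $\|e^{ik_ly}G_l''\|_{V'}\ll R^{-3/4}g_l$. The sum of these norms over $l$ is $O(R^{-1/4}g)$.

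The remaining function $\Theta=\sum_le^{ik_ly}G_l'$ has frequencies of size $O(R)$. The Sobolev inequality on each $V'$, followed by Cauchy–Schwarz on the Fourier side, gives
$$\sum_{V'}|V'|\,\|\Theta\|_{V'}^2\ll\sum_{p=0}^2R^{-2p}\|\Theta^{(p)}\|_2^2\ll\|\Theta\|_2^2\ll g^2\sup_{k\in\mathbb R}\sum_l(1+|k-k_l|)^{-4/3}.$$
The supremum is $O(1)$ if $j$ is good, and at most $R$ always. Undoing the rescaling and summing over $I$ and $V$ proves (5.4).

By (5.2)–(5.4), the squared operator norm is $\ll RH^3C^Je^{N_1+N_2-\mathfrak g}$ for an absolute $C$. Choose $R$ with $C\le R^\varepsilon$. ∎

## 6. The joint distribution of length and gradient

Let $\Gamma(M)=\{\gamma\in\Gamma:|\ell_\gamma-L|\le M\}$, a set with $O_M(X)$ elements. Let $h_\gamma$ be the initial vector of $[z,\gamma w]$. Call $\gamma$ *typical* if the initial vectors of $[z,\gamma w]$ and $[w,\gamma^{-1}z]$ are both typical. For $\mathcal G\subset\Gamma(M)$ put
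$$\mu_{\mathcal G}=\sum_{\gamma\in\mathcal G}\delta_{(\ell_\gamma,S_\gamma)},\qquad\hat\mu_{\mathcal G}(\tau,\xi)=\sum_{\gamma\in\mathcal G}e^{i(\tau\ell_\gamma+\xi\cdot S_\gamma)}.$$

A *profile* is a function $P=S_h$ on $[0,L]$, for some $h\in G$, extended continuously by constants to $\mathbb R$. Put
$$\Gamma(P,M)=\{\gamma\in\Gamma(M):|S_{h_\gamma}-P|\le M\text{ on }[0,L]\}.$$
In this section constants may depend on $M$ and $\varepsilon$, except that those in $O(\varepsilon)$ and $O(\varepsilon L)$ depend only on $d$.

### 6.1 Cutting into blocks

Choose $0=t_0<t_1<\dots<t_k=L$ with $k\ge3$. Assume that $W_j=t_j-t_{j-1}\ge\varepsilon L$ for all $j$, and that $W_j=W_*$ is the same for all $j\ge2$. Let $\mathcal B$ be the ball of radius $L^{-2}$ about the identity of $G$ in a left-invariant metric.

For $\mathbf b=(b_1,\dots,b_{k-1})\in G^{k-1}$ put $z_0=z$, $z_j=b_j(i)$, $z_k=w$, and
$$\nu_j=\#\{g\in\Gamma:\rho(z_j,gz_j)\le1\},\qquad\nu=\nu_1\cdots\nu_{k-1}.$$
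These weights account for the cusps. We have $\nu_0,\nu_k\ll1$. By a covering argument, a ball of bounded radius contains $gz_j$ for $O(\nu_j)$ elements $g$. By the pigeonhole principle, $\gg L^{-6}\nu_j$ elements $g$ move $b_j$ by at most $L^{-2}/2$.

A *$\mathbf b$-factorization* of $\gamma$ is an expression $\gamma=g_1\cdots g_k$ in $\Gamma$ with
$$g_1\cdots g_jb_j\in h_\gamma a_{t_j}\mathcal B\qquad(0<j<k).$$
The part of $\Gamma\backslash G$ within distance $L$ of $z$ has an $L^{-2}/2$-net of size $L^{O(1)}$. Take the $b_j$ from fixed lifts of such a net. There are then $L^{O(1)}$ tuples $\mathbf b$, and each $\gamma\in\Gamma(M)$ has at least $L^{-O(1)}\nu$ factorizations for one of them.

Given $\mathcal G$ and $\mathbf b$, let $A_j$ be the set of all $g_j$ that occur in $\mathbf b$-factorizations of elements of $\mathcal G$. For an arbitrary tuple $\mathbf g\in A_1\times\dots\times A_k$, put $o_j=g_1\cdots g_jz_j$ and $h_j=g_1\cdots g_jb_j$. Define
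$$\mu_{\mathbf b}=\nu^{-1}\sum_{\mathbf g}\delta_{D(o_0,o_k)},\qquad\text{so that}\qquad\mu_{\mathcal G}\le L^{O(1)}\sum_{\mathbf b}\mu_{\mathbf b}. \tag{6.1}$$

**Geometry of a tuple.** We have $h_{j-1}^{-1}h_j\in\mathcal Ba_{W_*}\mathcal B$ for $1<j<k$. At the ends, $h_1^{-1}o_0\in\mathcal Ba_{-W_1}(i)$ and $h_{k-1}^{-1}o_k\in\mathcal Ba_{W_*+O(1)}(i)$. By induction, in the frame $h_j$ all earlier points $o_l$ have the form $p_u$ and all later ones have the form $q_v$, with $|u|,|v|\ll L^{-2}$. By (3.3), $\rho(o_0,o_k)=L+O(1)$, and $o_j$ is within $O(1)$ of the point at time $t_j$ on the ray from $o_0$ through $o_k$.

It follows that each element of $\Gamma$ is the product of $O(\nu)$ tuples. Moreover, each block of this ray stays within $O(1)$ of a $\Gamma$-translate of the corresponding block of some element of $\mathcal G$. By (3.1), there is $M^+$, depending only on $M$ and $\varepsilon$, such that
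$$\mathcal G=\Gamma(P,M)\quad\Longrightarrow\quad\mu_{\mathbf b}\le O(1)\,\mu_{\Gamma(P,M^+)}. \tag{6.2}$$

For $1\le j\le k-2$, write $h_{j+1}=h_jb\,a_{W_*}b'$ with $b,b'\in\mathcal B$. Apply Lemma 4(a) to $o_{j-1},o_j,o_k,o_{j+1}$ in the frame $h_jb\,a_{W_*/2}$, where all four coordinates are $O(e^{-W_*/2})$. Summing over $j$ gives
$$D(o_0,o_k)=\sum_{j=1}^{k-1}D(o_{j-1},o_{j+1})-\sum_{j=1}^{k-2}D(o_j,o_{j+1})+O(Le^{-W_*}). \tag{6.3}$$
Let $\mu^*_{\mathbf b}$ be the measure obtained from $\mu_{\mathbf b}$ by dropping this error term for each tuple.

**Fourier transform.** Let $\zeta=(\tau,\xi)$, and let $\mathsf M_j$ be the $A_j\times A_{j+1}$ matrix with entries
$$\exp\big(i\zeta\cdot D(g^{-1}z_{j-1},g'z_{j+1})\big),\qquad g\in A_j,\ g'\in A_{j+1}.$$
Each term of the second sum in (6.3) depends on a single block. Hence
$$|\hat\mu^*_{\mathbf b}(\zeta)|^2\le\nu^{-2}|A_1||A_k|\prod_{j=1}^{k-1}\|\mathsf M_j\|^2.$$

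In the frame $b_j$, write $g^{-1}z_{j-1}=p_{x+it}$ and $g'z_{j+1}=q_{y+is}$. Then $t\asymp e^{-W_j}$ and $s\asymp e^{-W_{j+1}}$. Two points with $|x-x'|\ll e^{-W_j}$ are at bounded hyperbolic distance. So $A_j$ splits into $O(\nu_{j-1})$ subsets, in each of which distinct elements satisfy $|x-x'|\ge\max(e^{-W_j},t,t')$. Likewise $A_{j+1}$ splits into $O(\nu_{j+1})$ subsets separated in $y$.

Let $\mathsf N_j$ be the largest norm of the resulting submatrices. Then $\|\mathsf M_j\|^2\ll\nu_{j-1}\nu_{j+1}\mathsf N_j^2$, and therefore
$$|\hat\mu^*_{\mathbf b}(\zeta)|^2\ll\frac{|A_1|}{\nu_1}\,\frac{|A_k|}{\nu_{k-1}}\prod_{j=1}^{k-1}\mathsf N_j^2,\qquad|A_1|\ll e^{W_1},\quad|A_k|\ll e^{W_k}. \tag{6.4}$$

By Lemma 4(b) and (3.1), each submatrix satisfies (5.1), with $N_1=W_j$, $N_2=W_*$ and $H=O(L^2)$, in the following two cases. Here $C_1=C_1(M,\varepsilon)$ is sufficiently large.

- **Case A:** $|\xi|\le L^{-3}|\tau|$ and $\mathcal G$ is arbitrary. Take $\omega=2\tau$ and $\kappa=C_1L^{-2}|\tau|$.
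- **Case B:** $\mathcal G=\Gamma(P,M)$. Take
$$\omega(n,n')=2\tau-2\xi\cdot\big(P(t_j+n')-P(t_j-n)\big),\qquad\kappa=C_1(|\xi|+L^{-2}|\tau|).$$

### 6.2 Atypical elements in a thin annulus

**Proposition 7.** *Let $c$ be as in Proposition 5. If $\theta\in\mathbb R^d$, $|\theta|\le L^{-3}$, and $I$ is an interval with $|I|\ge LX^{-1/3}$, then*
$$\#\{\gamma\in\Gamma(2)\text{ atypical}:\ell_\gamma+\theta\cdot S_\gamma\in I\}\ll|I|X^{1-c/3}.$$

*Proof.* We may assume $|I|=LX^{-1/3}$. By the symmetry between $z$ and $w$, it suffices to treat the set $\mathcal G$ of $\gamma\in\Gamma(2)$ with $h_\gamma$ atypical. Use three blocks of length $L/3$. Proposition 5 gives $|A_1|\ll\nu_1X^{1/3-c}$.

For $L^3\le|\tau|\le|I|^{-1}$, apply Lemma 6 in Case A, with $c/10$ in place of $\varepsilon$. Here $\mathfrak g=W=\log|\tau|+O(\log L)$. For $|\tau|\le L^3$, use the trivial bound $\mathsf N_j^2\ll e^{2L/3}$. In both ranges (6.4) gives
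$$|\hat\mu^*_{\mathbf b}(\tau,\tau\theta)|\le L^{O(1)}X^{1-c/2}(1+|\tau|)^{-1+c/10}.$$
The error in (6.3) is $O(|I|)$. By (6.1) and a Fejér majorant, the count is at most
$$L^{O(1)}|I|\max_{\mathbf b}\int_{|\tau|\le1/|I|}|\hat\mu^*_{\mathbf b}(\tau,\tau\theta)|\,d\tau\ll|I|X^{1-c/3}.\qquad∎$$

### 6.3 Typical elements

We use a standard consequence of the positivity of the Fejér kernel. Let $\mu$ be a finite positive measure and $\mathcal R$ a box centred at $0$. Let $Q$ run over a tiling by boxes with the reciprocal side lengths. Then
$$\int_{\mathcal R}|\hat\mu|^2\asymp|\mathcal R|\sum_Q\mu(Q)^2,\qquad\int_{\zeta_0+\mathcal R}|\hat\mu|^2\ll\int_{\mathcal R}|\hat\mu|^2\quad\text{for all }\zeta_0. \tag{6.5}$$
In particular, up to constants, the first integral is monotone in $\mu$ and is unaffected by moving mass across boundedly many tiles.

Put
$$K=X^{2/(3d+9)},\qquad T=X^{(1-\beta)/3},\qquad\text{so that}\qquad K^{d+3}=X^{2/3},\quad T^2K^d=X.$$

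**Proposition 8.** *For every small $\varepsilon$ there is $B$ such that the set $\mathcal G_0$ of typical elements of $\Gamma(2)$ satisfies*
$$\int_{|\tau|\le T,\ |\xi|_\infty\le K}|\hat\mu_{\mathcal G_0}|^2\le X^{2+O(\varepsilon)}.$$

*Proof.* For each $\gamma$, record which cube of a grid of side $q$ contains $S_{h_\gamma}(t)$ at the times $t=q,2q,\ldots\le L$. There are at most $C^{L/q}$ records, with $C$ independent of $q$. Elements with the same record have profiles within $O(q)$ of each other. Taking $q$ large, we cover $\mathcal G_0$ by at most $X^\varepsilon$ sets $\Gamma(P,M_0)$. Here $M_0=M_0(\varepsilon)$, and each $P$ is the profile $S_{h_\gamma}$ of a typical $\gamma$. By (6.5) it suffices to treat one such $P$.

Put
$$\mathcal R(\lambda)=\{|\tau|\le\lambda,\ |\xi|_\infty\le\min(\lambda,K)\},\qquad\mathcal I(M,\lambda)=\int_{\mathcal R(\lambda)}|\hat\mu_{\Gamma(P,M)}|^2 .$$
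We claim that if $B$ is large in terms of $M$ and $\varepsilon$, then for $X^\varepsilon\le\lambda\le T$,
$$\mathcal I(M,\lambda)\le L^{O(1)}\big(\mathcal I(M^+,\lambda^{1-\varepsilon})+X^{2+O(\varepsilon)}\big). \tag{6.6}$$

Apply §6.1 to $\Gamma(P,M)$ with $W_*=\log(L\lambda)$ and $\varepsilon L\le W_1<\varepsilon L+W_*$. The error in (6.3) is $O(1/\lambda)$. By (6.1) and (6.5), it suffices to bound $\int_{\mathcal R(\lambda)}|\hat\mu^*_{\mathbf b}|^2$. By (6.2) and (6.5), the part over $\mathcal R(\lambda^{1-\varepsilon})$ is $O(\mathcal I(M^+,\lambda^{1-\varepsilon}))$.

On the remaining region $\lambda^{1-\varepsilon}\le|\zeta|\ll\lambda$. Apply Lemma 6 in Case B. Its parameter $W=\log(\Lambda\kappa)$ lies in $[(1-2\varepsilon)W_*,W_*]$. So the intervals $[t_j-\min(W_j,W),t_j]$, for $0<j<k$, have disjoint interiors and cover $[0,L-W]$ up to measure $O(\varepsilon L)$. Substituting $t=t_j-n$ in the definition of $\mathfrak g$ and using (6.4), we obtain
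$$|\hat\mu^*_{\mathbf b}(\zeta)|^2\le X^{2+O(\varepsilon)}e^{-|\Sigma|},$$
where
$$\Sigma=\{t\in[0,L-W]:|\tau-\xi\cdot(P(t+W)-P(t))|>\Lambda\kappa\}.$$

*Suppose $|\tau|\ge L^2|\xi|$.* Then $\Sigma=[0,L-W]$, and the bound is at most $X^{1+O(\varepsilon)}T$. This region has volume $O(TK^d)$, so it contributes $X^{2+O(\varepsilon)}$.

*Suppose $|\tau|<L^2|\xi|$.* Then $\kappa\le2C_1|\xi|$, so $\varepsilon L/2\le W\le\log K+O(1)$. If $t\notin\Sigma$, then $P(t+W)-P(t)$ lies within $2C_1\Lambda$ of the hyperplane $\{s:\xi\cdot s=\tau\}$. Take $B\ge2C_1\Lambda$. Typicality at the two ends gives
$$|\Sigma|\ge2(L/3-W)-O(\varepsilon L).$$
The bound is therefore at most $X^{4/3+O(\varepsilon)}K^2$. This region has volume $O(L^2K^{d+1})$, so it also contributes $X^{2+O(\varepsilon)}$. This proves (6.6).

Starting from $(M_0,T)$, iterate (6.6) until $\lambda<X^\varepsilon$, where trivially $\mathcal I\le X^{2+O(\varepsilon)}$. The number of iterations and all the resulting values of $M$ depend on $\varepsilon$ but not on $B$. So one choice of $B$ serves at every step. ∎

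## 7. Proof of Theorem 2

Fix a small $\varepsilon$. Choose $B$ by Proposition 8, then $c$ by Proposition 5. Put
$$\eta=\min(\varepsilon,c/9),\qquad\delta=X^{-1/3+2\eta},\qquad\delta_1=X^{-1/3-\eta},\qquad r=X^{-1/5}.$$
Choose real $\psi,\psi^+\in C_c^\infty(-1,1)$ of integral 1, with $\psi^+\ge0$ and $\hat\psi(\tau)=1+O(|\tau|^{2/\eta})$ near $0$. Write $\psi_\delta(t)=\delta^{-1}\psi(t/\delta)$. For a given $m$, abbreviate the two functions in Theorem 2 by $N(t)$ and $\mathcal M(t)$.

### Step 1: the smoothed count

For every fixed $m$ and $t=L+O(1)$,
$$N*\psi_\delta(t)=\mathcal M(t)+O_m(X^{2/3-\eta}). \tag{7.1}$$
This is Selberg's argument, which we recall.

Let $\varphi_\lambda$ be the spherical function with eigenvalue $\frac14+\lambda^2$. For real $\lambda$, the spherical transform of the ball of radius $t$ is
$$H_t(\lambda)=-2\pi(\tfrac14+\lambda^2)^{-1}\sinh t\;\varphi_\lambda'(t).$$
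We use the following standard bounds for $t\ge1$ ([Ch, Lemma 2.4]; see also [CD, Lemma 2.1]).

- For real $|\lambda|\ge1$: $|H_t(\lambda)|\ll e^{t/2}|\lambda|^{-3/2}$ and $|\varphi_\lambda(t)|\ll e^{-t/2}|\lambda|^{-1/2}$.
- For real $|\lambda|\le1$: $|H_t(\lambda)|\ll te^{t/2}$.
- At the small eigenvalue $s_j(1-s_j)$, the transform is $c(s_j)e^{s_jt}+O(e^{t/2})$.

One integration by parts shows that, after convolution in $t$ with $\psi_\delta$, the transform is $\ll X^{1/2}|\lambda|^{-3/2}(1+\delta|\lambda|)^{-1}$ for $|\lambda|\ge1$.

Now apply the pre-trace formula [Iw, Theorem 7.4]. The local spectral mass up to height $\lambda$, including the Eisenstein series, is $O(\lambda^2)$ [Iw, Proposition 7.2]. Summing dyadically gives a total error $O_m(X^{1/2}\delta^{-1/2}+LX^{1/2}+\delta^2X)$, which proves (7.1).

### Step 2: the exceptional set

For each large integer $L$, tile $U$ by cubes of side between $r/2$ and $r$. Take the centre of one of them as $m_0$, and define
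$$J(\theta)=\int_{X^{1/3-3\eta}\le|\tau|\le X^{1/3+2\eta}}|\hat\mu_{\mathcal G_0}(\tau,\tau\theta)|\,\frac{d\tau}{|\tau|}.$$
Since $d\ge4$, we have $\beta>0$ and $K\le X^{2/21}$. For small $\varepsilon$, every $\tau$ in this range therefore satisfies $|\tau|\ge T$ and $|\tau|r\ge K$.

Apply Cauchy–Schwarz, split the range of $\tau$ dyadically, and substitute $\xi=\tau\theta$. Cover each resulting box by translates of $\mathcal R(T)$. Proposition 8 and (6.5) give
$$r^{-d}\int_{|\theta|_\infty\le r}J(\theta)^2\,d\theta\le\frac{X^{2+O(\varepsilon)}}{TK^d}=X^{4/3-\beta/3+O(\varepsilon)}. \tag{7.2}$$

Subdivide each cube into *small cubes* of side $\asymp\delta_1/L$. Call a small cube *exceptional* if $J(m-m_0)>X^{2/3-\eta}$ at all of its points $m$. By (7.2) and Chebyshev's inequality, the number of exceptional small cubes in $U$ is at most
$$(L/\delta_1)^dX^{-\beta/3+O(\varepsilon)}.$$
Let $\mathcal E_\varepsilon$ be the set of points lying in exceptional cubes for infinitely many $L$. Summing powers of the diameters of these cubes over $L$ gives
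$$\dim_H\mathcal E_\varepsilon\le d-\beta+O(\varepsilon). \tag{7.3}$$

### Step 3: removing the smoothing

Fix $m\in U\setminus\mathcal E_\varepsilon$ and a large integer $L$. The small cube containing $m$ contains a point $m_0+\theta$ with $J(\theta)\le X^{2/3-\eta}$.

Put $\ell'_\gamma=\ell_\gamma+\theta\cdot S_\gamma$ for $\gamma\in\Gamma(2)$, and $\ell'_\gamma=\ell_\gamma(m)$ otherwise. By Lemma 3,
$$|\ell_\gamma'-\ell_\gamma(m)|\ll\delta_1+L^2r^2\ll\delta_1 .$$
The same lemma shows that $\ell_\gamma'\notin[L-\frac12,L+\frac32]$ when $\gamma\notin\Gamma(2)$.

Let $N^+$ be the convolution of $t\mapsto\#\{\gamma:\ell_\gamma'\le t\}$ with $\psi^+_{\delta_1}$. Then
$$N^+(t-C\delta_1)\le N(t)\le N^+(t+C\delta_1). \tag{7.4}$$

Let $t\in[L-\frac14,L+\frac54]$. By (1.2), only $O_m(\delta X)$ elements contribute to $(N^+-N)*\psi_\delta(t)$, and each contributes $O(\delta_1/\delta)$. With (7.1) this gives
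$$N^+*\psi_\delta(t)=\mathcal M(t)+O_m(X^{2/3-\eta}).$$

It remains to estimate
$$N^+(t)-N^+*\psi_\delta(t)=\sum_{\gamma\in\Gamma(2)}\chi(t-\ell'_\gamma),\qquad\chi=1_{[0,\infty)}*(\psi^+_{\delta_1}-\psi^+_{\delta_1}*\psi_\delta).$$
The function $\chi$ is bounded and supported in $[-2\delta,2\delta]$. By Proposition 7, the atypical elements contribute
$$O(\delta X^{1-c/3})=O(X^{2/3-\eta}).$$

For the typical elements use Fourier inversion and
$$|\hat\chi(\tau)|=|\hat\psi^+(\delta_1\tau)|\,|1-\hat\psi(\delta\tau)|\,/\,|\tau|.$$
The ranges $|\tau|\le X^{-\eta}/\delta$ and $|\tau|\ge X^\eta/\delta_1$ contribute $O(1)$, by the choice of $\psi$ and the rapid decay of $\hat\psi^+$. The remaining range contributes $O(J(\theta))=O(X^{2/3-\eta})$, uniformly in $t$.

Hence $N^+(t)=\mathcal M(t)+O_m(X^{2/3-\eta})$. Since $\mathcal M'(t)\ll_mX$, the inequalities (7.4) give
$$N(t)=\mathcal M(t)+O_m\big(e^{(2/3-\eta)t}\big)\qquad(L\le t\le L+1)$$
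for all large integers $L$. Enlarging the constant gives the estimate for all $t\ge1$.

For one sufficiently small $\varepsilon$, the set $\mathcal E_\varepsilon$ has measure zero, so a single $\eta$ works almost everywhere on $U$. The set of $m$ for which no $\eta>0$ works lies in every $\mathcal E_\varepsilon$. By (7.3), its Hausdorff dimension is at most $d-\beta$. This proves Theorem 2, and with it Theorem 1. ∎
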